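\documentclass[11pt,reqno]{amsart}
\usepackage{amsfonts,amsmath,amssymb}
\newcommand{\cx}{{\mathbb{C}}}
\newcommand{\e}{\varepsilon}
\newcommand{\del}{\partial}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}
\newtheorem{thm}{Theorem}
\newtheorem{propos}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{exa}[thm]{Example}

\title[Proper holomorphic mappings without pseudoconvexity]
{Extension and critical sets of proper holomorphic mappings without pseudoconvexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every proper holomorphic map between bounded domains in $\cx^n$ with smooth
real analytic boundaries extends holomorphically across the boundary, and that each component
of its critical set at a boundary point meets both sides of the boundary. No pseudoconvexity
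and no boundary regularity of the map are assumed, and the result is local on both boundaries.
For maps into higher dimensions, the statement on critical sets needs pseudoconvexity of the
target only, and an example shows that this condition cannot be removed.
\end{abstract}

\maketitle

\section{Introduction and main results}

Our main result describes a proper holomorphic map, together with its critical set, near a
real analytic piece of the boundary.

\begin{thm}\label{t.1}
Let $D,D'\subset\cx^n$, $n\ge2$, be bounded domains and $f:D\to D'$ a proper holomorphic map.
Let $a\in\del D$ and $a'\in\del D'$ be such that $f(z^\nu)\to a'$ for some sequence
$z^\nu\to a$ in $D$. Suppose that $\del D$ near $a$ and $\del D'$ near $a'$ are smooth real
analytic hypersurfaces of finite type. Then
\begin{enumerate}
\item[(i)] $f$ extends holomorphically to a neighbourhood of $a$;
\item[(ii)] every irreducible component of the germ at $a$ of the critical set of the
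extension meets both sides of $\del D$.
\end{enumerate}
\end{thm}

A germ at $a$ {\it meets both sides} of $\del D$ if each of its representatives contains
points of $D$ and points outside $\overline D$. Pinchuk and Shafikov \cite[Theorem~1]{PS}
proved that the $(n-1)$-dimensional components of the critical set enter $D$, assuming that
$f$ extends holomorphically to $a$ and that both boundaries are pseudoconvex.
Theorem~\ref{t.1} removes these two assumptions for bounded domains of equal dimension.

Part (i) settles the conjecture on boundary regularity that motivated \cite{PS}.

\begin{thm}\label{t.2}
Let $D,D'\subset\cx^n$, $n\ge2$, be bounded domains with smooth real analytic boundaries.
Then every proper holomorphic map $f:D\to D'$ extends holomorphically to a neighbourhood
of $\overline D$.
\end{thm}

For strictly pseudoconvex domains this goes back to Lewy~\cite{L} and Pinchuk~\cite{P}. It
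was later obtained under each of the following additional hypotheses:
\begin{enumerate}
\item[(1)] both domains are pseudoconvex (Baouendi--Rothschild~\cite{BR},
Diederich--Fornaess~\cite{DF88});
\item[(2)] $n=2$ (Diederich--Pinchuk~\cite{DP95});
\item[(3)] $\del D'$ is real algebraic (Shafikov~\cite{Sh});
\item[(4)] $f$ is continuous on $\overline D$ (Diederich--Pinchuk~\cite{DP03});
\item[(5)] $f$ extends as a holomorphic correspondence or, more generally, its graph extends
as an analytic set (\cite{DP98}, \cite{DP04}, \cite[Theorem~2]{PS}).
\end{enumerate}
Local results in $\cx^2$ are due to Shafikov and Verma \cite{SV03,SV10}. At points where
$\del D$ is not pseudoconvex, they assume that the cluster set of a whole piece of $\del D$
lies in the real analytic piece of $\del D'$. Theorem~\ref{t.1} requires a single cluster value.

The theorem of \cite{PS} also allows unbounded domains and targets of higher dimension. In
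that setting we keep the assumption that $f$ extends, and we weaken the conditions on the
boundaries.

\begin{thm}\label{t.3}
Let $D\subset\cx^n$, $D'\subset\cx^N$, $2\le n\le N$, be domains and $f:D\to D'$ a proper
holomorphic map that extends holomorphically to a neighbourhood of $a\in\del D$. Suppose that
$\del D$ is smooth near $a$ and of finite type at $a$, and that $\del D'$ is smooth near
$f(a)$. If $N>n$, suppose also that $D'$ is pseudoconvex near $f(a)$. Then every
$(n-1)$-dimensional irreducible component of the germ at $a$ of the critical set of $f$ meets
both sides of $\del D$.
\end{thm}

Examples in Section~\ref{s.crit} show that for $N>n$ the pseudoconvexity of $D'$ cannot be
omitted, and that the conclusion fails for components of dimension $n-2$.

The main work in this paper is to prove that the map in Theorem~\ref{t.1} is H\"older
continuous near $a$. Holomorphic extension then follows from the local form of~(4), which we
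quote. For pseudoconvex domains, continuity is classically derived from an estimate
$\dist(f(z),\del D')\le C\dist(z,\del D)^\beta$, obtained by applying the Hopf lemma to a
bounded plurisubharmonic exhaustion function (see \cite{DF79}). A domain that is not
pseudoconvex has no such function. We use instead a plurisubharmonic function comparable to
$-\delta^\eta$, where $\delta$ is the distance to the boundary of the {\it envelope of
holomorphy} of $D$. We need it only on $D$, so the regularity of the envelope plays no role.
Where $\delta$ is small, the Hopf lemma gives the required estimate. Where $\delta$ is large,
$f$ extends to a large ball, and the Cauchy inequalities give it.

\section{Background: the envelope of holomorphy and finite type}

We write $\Delta$ for the unit disc, $B(z,r)$ for a Euclidean ball, and
$d_D(z)=\dist(z,\del D)$. The letters $c$ and $C$ denote positive constants that may change
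from line to line. The boundary of $D$ is smooth (real analytic) near $p$ if
$D=\{\rho<0\}$ near $p$, where $\rho$ is $C^\infty$ (real analytic) and $\nabla\rho\ne0$.
If $v$ is the inner unit normal at such a point, there are a ball $B$ centred at $p$ and
$t_0>0$ such that
\begin{equation}\label{e.cone}
z+tv\in D,\quad d_D(z+tv)\ge t/2\qquad\text{for } z\in D\cap B,\ 0\le t\le t_0 .
\end{equation}

Let $D\subset\cx^n$ be a bounded domain and $\pi:\widehat D\to\cx^n$ its envelope of
holomorphy, a pseudoconvex Riemann domain containing $D$ (see \cite[Chapters~1--2]{JP}). For
$z\in D$, let $\delta(z)$ be the largest $r$ such that $\pi$ maps a neighbourhood of $z$ in
$\widehat D$ biholomorphically onto $B(z,r)$. A holomorphic function $g$ on $D$ extends to
$\widehat D$ and takes no new values there, as one sees by extending $1/(g-\lambda)$ for
$\lambda\notin g(D)$. In particular, $\pi$ is bounded. Thus $\delta$ has the following
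standard properties.
\begin{enumerate}
\item[(E1)] $d_D\le\delta\le C$, and $|\delta(z)-\delta(\tilde z)|\le|z-\tilde z|$ whenever
the segment $[z,\tilde z]$ lies in $D$.
\item[(E2)] $-\log\delta$ is plurisubharmonic on $D$.
\item[(E3)] If $g$ is bounded and holomorphic on $D$, its Taylor series at $z$ converges in
$B(z,\delta(z))$, and the sum is bounded there by $\sup_D|g|$.
\end{enumerate}

Finite type is understood in the sense of D'Angelo: the normalized orders of contact with
complex curves through the point are bounded. This condition is open, and the type is locally
bounded \cite{DA82}. A real analytic hypersurface is of finite type at $p$ exactly when it
contains no germ of a complex curve through $p$ \cite{DA93}. A compact real analytic
hypersurface in $\cx^n$ has this property at every point \cite{DF78}. We shall use the
following two theorems.

\begin{thm}[Diederich and Pinchuk, \cite{DP03}]\label{t.dp}
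Let $M$ and $M'$ be smooth real analytic hypersurfaces of finite type in open subsets of
$\cx^n$. Then every continuous CR map $M\to M'$ extends holomorphically to a neighbourhood
of $M$.
\end{thm}

\begin{thm}[Ebenfelt and Son, \cite{ES}]\label{t.es}
Let $M,M'\subset\cx^n$ be smooth real hypersurfaces, with $M$ of finite type at $a$. Let $f$
be a germ at $a$ of a holomorphic map with $f(M)\subset M'$ whose Jacobian determinant is not
identically zero. If $\rho'$ is a defining function of $M'$, then
$\nabla(\rho'\circ f)(a)\ne0$.
\end{thm}

In \cite{ES} only finite type in the sense of Kohn and Bloom--Graham is required, which is a
weaker condition. The next lemma is a quantitative form of the absence of complex curves. It
does not involve the sign of the Levi form.

\begin{lem}\label{l.disc}
Let $\rho$ be a real analytic defining function of a hypersurface $M$ of finite type in an
open set $U\subset\cx^n$, and let $U_0\Subset U$. There are $C,\kappa>0$ such that every
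holomorphic map $g:\Delta\to U_0$ satisfies
$$
|g'(0)|\le C\Big(\int_\Delta|\rho\circ g|\,dA\Big)^{\kappa}.
$$
\end{lem}

\begin{proof}
Choose $U_0\Subset U_1\Subset U$ and an integer $k$ that bounds the type of $M$ in $U_1$. Let
$T=\sum_{p+q\le k}T_{pq}\zeta^p\bar\zeta^q$ be the Taylor polynomial of $\rho\circ g$ at $0$.
Then $\Phi=\sum|T_{pq}|^2$ is a real analytic function of the jet
$J=(g(0),g'(0),\dots,g^{(k)}(0))\in U_1\times\cx^{nk}$. If $\Phi(J)=0$, then $g'(0)=0$, since
otherwise the polynomial curve with jet $J$ would have contact of order greater than $k$
with $M$. By the Cauchy inequalities, the jets of maps $\Delta\to U_0$ lie in a compact subset
of $U_1\times\cx^{nk}$. The \L ojasiewicz inequality \cite[Theorem~6.4]{BM} therefore gives
$|g'(0)|\le C\Phi^{\kappa_1}$ for some $\kappa_1>0$.

Put $I=\int_\Delta|\rho\circ g|\,dA$, so that $I\le C$. The derivatives of $\rho\circ g$ of
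order $k+1$ are bounded on $\{|\zeta|\le1/2\}$ uniformly in $g$. All norms on polynomials of
degree at most $k$ are equivalent, so for $0<r\le1/2$
$$
r^k\Phi^{1/2}\le C\int_\Delta|T(r\zeta)|\,dA\le C\,(r^{-2}I+r^{k+1}).
$$
Taking $r=cI^{1/(k+3)}$, or letting $r\to0$ if $I=0$, we obtain
$\Phi^{1/2}\le CI^{1/(k+3)}$.
\end{proof}

\section{Proof of Theorems~\ref{t.1} and~\ref{t.2}}

Both theorems rest on the following estimate.

\begin{propos}\label{p.dist}
Under the hypotheses of Theorem~\ref{t.1} there are neighbourhoods $V\ni a$, $V'\ni a'$ and
constants $C,\theta>0$ such that
\begin{equation}\label{e.dist}
d_{D'}(f(z))\le C\,\delta(z)^\theta\qquad\text{for } z\in D\cap V\cap f^{-1}(V').
\end{equation}
\end{propos}

\begin{proof}[Proof of Theorem~\ref{t.1}]
We first show that
\begin{equation}\label{e.cauchy}
d_{D'}(f(z))\le C\,\frac{d_D(z)}{\delta(z)},\qquad z\in D .
\end{equation}
If $\delta(z)\le2d_D(z)$, this holds because $D'$ is bounded. Otherwise let $p\in\del D$ be a
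point nearest to $z$, and let $\tilde f$ be the sum of the Taylor series of $f$ at $z$. By
(E3) and the Cauchy inequalities, $|\tilde f'|\le C/\delta(z)$ on $B(z,\delta(z)/2)$, and this
ball contains $p$. The segment $[z,p)$ lies in $B(z,d_D(z))\subset D$, where $\tilde f=f$.
Since $f$ is proper, $\tilde f(p)\in\del D'$. Hence
$d_{D'}(f(z))\le|\tilde f(z)-\tilde f(p)|\le Cd_D(z)/\delta(z)$.

Raise \eqref{e.cauchy} to the power $\theta$ and multiply by \eqref{e.dist}. The function
$\delta$ cancels, and with $\beta=\theta/(1+\theta)$ we get
\begin{equation}\label{e.beta}
d_{D'}(f(z))\le C\,d_D(z)^\beta,\qquad z\in D\cap V\cap f^{-1}(V').
\end{equation}

Let $\rho'$ be a real analytic defining function of $D'$ near $a'$. Shrink $V'$ so that
Lemma~\ref{l.disc} applies to $\rho'$ with $U_0=V'$, and so that $|\rho'|\le Cd_{D'}$ on
$D'\cap V'$. Choose balls $V_1\Subset V$ centred at $a$ and $V_1'=B(a',2r)\Subset V'$. As $f$
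is bounded, $|f'|\le C/d_D$ on $D$. So there is $c\in(0,1/2)$ such that, for every
$z\in D\cap V_1\cap f^{-1}(V_1')$, the ball $B(z,c\,d_D(z))$ lies in $V$ and is mapped
into~$V'$. For a unit vector $\xi$ put $g(\zeta)=f(z+c\,d_D(z)\zeta\xi)$. Then
$|\rho'\circ g|\le Cd_D(z)^\beta$ on $\Delta$ by \eqref{e.beta}, and Lemma~\ref{l.disc} yields
$\alpha\in(0,1)$ with
\begin{equation}\label{e.der}
|f'(z)|\le C\,d_D(z)^{\alpha-1},\qquad z\in D\cap V_1\cap f^{-1}(V_1').
\end{equation}

We now integrate this estimate, using the localization argument familiar from \cite{FR}. Let
$v$ be the inner unit normal at $a$. For $z,\tilde z\in D$ close to $a$ and
$l=|z-\tilde z|$, consider the polygonal path with vertices $z$, $z+4lv$, $\tilde z+4lv$,
$\tilde z$. By \eqref{e.cone} it lies in $D$, and the integral of $d_D^{\alpha-1}$ along it is
at most $Cl^\alpha$. Therefore, if $V_2\ni a$ is small enough, then for
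$z,\tilde z\in D\cap V_2$ the path lies in $V_1$, and the integral along it of the right-hand
side of \eqref{e.der} is less than $r$. By hypothesis we can choose $z\in D\cap V_2$ with
$|f(z)-a'|<r$. The image of a path starting at this $z$ cannot leave $V_1'$, because up to the
first exit it would have length less than $r$. Thus $f(D\cap V_2)\subset V_1'$, and
\eqref{e.der} holds throughout $D\cap V_2$. The same paths now give
$|f(z)-f(\tilde z)|\le C|z-\tilde z|^\alpha$ for $z,\tilde z\in D$ near $a$.

Hence $f$ extends continuously to $\overline D$ near $a$. Its boundary values form a
continuous CR map into $\del D'\cap V'$. By Theorem~\ref{t.dp} this map extends
holomorphically to a neighbourhood of $a$, and by the boundary uniqueness theorem the
extension agrees with $f$ on $D$ near $a$. This proves (i).

The Jacobian determinant of a proper map is not identically zero, so the critical set of the
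extension is empty or of pure dimension $n-1$. Thus (ii) follows from Theorem~\ref{t.3}, which
is proved independently in Section~\ref{s.crit}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.2}]
Both boundaries are of finite type by \cite{DF78}. Since $f$ is proper and $D'$ is bounded,
$f$ has a cluster value in $\del D'$ at every $a\in\del D$. By Theorem~\ref{t.1}, $f$ extends
from $D\cap B(a,3r_a)$ to $B(a,3r_a)$ for some $r_a>0$. If two of the balls $B(a,r_a)$
intersect, the smaller one lies in the triple of the larger one, so the two extensions agree
on it. The extensions to the balls $B(a,r_a)$ therefore fit together.
\end{proof}

It remains to prove Proposition~\ref{p.dist}. For pseudoconvex $D$ we have $\delta=d_D$, and
the next lemma is then a form of the theorems of Diederich and Fornaess \cite{DF77} and
Harrington~\cite{H}. The functions $u_t$ in its proof are modelled on those of
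Demailly~\cite{De}, and the passage from $u_t$ to a power of the distance follows an idea of
Chen~\cite{Chen}. The new point is that the construction works on a domain that is not
pseudoconvex, once $d_D$ is replaced by $\delta$.

\begin{lem}\label{l.psh}
Let $D\subset\cx^n$ be a bounded domain and $K\subset\overline D$ a compact set such that
$\del D$ is smooth near each point of $K\cap\del D$. Then there are a neighbourhood $W$ of
$K$, a continuous plurisubharmonic function $\phi$ on $D\cap W$, and constants $C,c_0>0$,
$0<\eta<1$, such that
\begin{equation}\label{e.phi}
-C\delta^\eta\le\phi\le-c_0\,\delta^\eta\qquad\text{on } D\cap W.
\end{equation}
\end{lem}

\begin{proof}
Choose finitely many balls $B_j'\Subset B_j$, unit vectors $v_j$ and $t_0>0$ such that
$W=\bigcup B_j'$ contains $K$ and \eqref{e.cone} holds for each pair $B_j,v_j$. (For a ball
$B_j\Subset D$ any $v_j$ will do.) Let $z\in D\cap B_j$ and $0<t\le t_0$. By (E1) and
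\eqref{e.cone},
\begin{equation}\label{e.shift}
\delta(z)+t\ \ge\ \delta(z+tv_j)\ \ge\ \max\{\delta(z)-t,\ t/2\}\ \ge\ \tfrac15(\delta(z)+t).
\end{equation}
Take $\chi_j\in C_0^\infty(B_j)$ with $0\le\chi_j\le1$ and $\chi_j=1$ on $B_j'$. Choose $A_1$
so that all the functions $2\chi_j+A_1|z|^2$ are plurisubharmonic, and set
$$
u_t(z)=\max_{j:\,z\in B_j}\Big\{\log\frac{t}{\delta(z+tv_j)}+2\chi_j(z)\Big\}+A_1|z|^2-A_2,
\qquad z\in D\cap W .
$$
By \eqref{e.shift} and $\log5<2$, a term with $\chi_j(z)=0$ is smaller than a term with
$\chi_i(z)=1$. So the $j$-th term does not affect the maximum near $\del B_j$, and by (E2) the
function $u_t$ is continuous and plurisubharmonic. For a suitable constant $A_2$,
\eqref{e.shift} also gives
\begin{equation}\label{e.ut}
-A\le u_t+\log(1+\delta/t)\le-1,
\end{equation}
with $A>1$ independent of $t$.

Put $L=A+1$, $t_k=t_0e^{-kL^2}$ and $\phi_k=L^{-k}u_{t_k}$ for $k\ge0$. By \eqref{e.ut},
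\begin{equation}\label{e.layers}
\begin{gathered}
\phi_k\le-L^{-k}\ \text{ everywhere},\qquad
\phi_k>-L^{1-k}\ \text{ on }\{\delta\le t_k\},\\
\phi_{k+1}\le-L^{-k-1}L^2=-L^{1-k}\ \text{ on }\{\delta=t_k\}.
\end{gathered}
\end{equation}
Hence on the set $\{\delta=t_k\}$, and so in a neighbourhood of it, $\phi_k$ exceeds
$\phi_{k+1}$ and, if $k\ge1$, also $\phi_{k-1}$. Define
$$
\phi=\phi_0\ \text{ on }\{\delta\ge t_0\},\qquad
\phi=\max\{\phi_k,\phi_{k+1}\}\ \text{ on }\{t_{k+1}\le\delta\le t_k\}.
$$
Then $\phi=\phi_k$ near $\{\delta=t_k\}$, so $\phi$ is well defined, continuous and
plurisubharmonic on $D\cap W$. On $\{t_{k+1}\le\delta\le t_k\}$ we have
$-L^{1-k}\le\phi\le-L^{-1-k}$ by \eqref{e.layers}, and $L^{-k}=(t_k/t_0)^\eta$ with
$\eta=L^{-2}\log L$. On $\{\delta\ge t_0\}$ both $-\phi$ and $\delta$ lie between positive
constants. This proves \eqref{e.phi}.
\end{proof}

Recall that $f:D\to D'$ is a branched covering of some finite multiplicity $m$
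\cite[Chapter~15]{R}. We write $z^1(w),\dots,z^m(w)$ for the preimages of $w\in D'$, counted
with multiplicity. Symmetric polynomials in these points are holomorphic functions of $w$, and
they are bounded because $D$ is bounded.

\begin{proof}[Proof of Proposition~\ref{p.dist} when $\del D$ and $\del D'$ are smooth everywhere]
Apply Lemma~\ref{l.psh} with $K=\overline D$. The function $\max_j\phi(z^j(w))$ is negative
and plurisubharmonic on $D'$, so by the Hopf lemma it is at most $-c\,d_{D'}(w)$. Taking
$w=f(z)$ we obtain
$$
c\,d_{D'}(f(z))\le-\phi(z)\le C\delta(z)^\eta,\qquad z\in D. \qedhere
$$
\end{proof}

This case is all that Theorem~\ref{t.2} requires. In general $\phi$ is defined only near $a$,
and the Hopf lemma has to be localized. From now on $W$, $\phi$, $c_0$ and $\eta$ are those
given by Lemma~\ref{l.psh} for $K=\{a\}$.

\begin{lem}\label{l.kob}
There are a neighbourhood $V_0\subset W$ of $a$ and $C,\gamma>0$ such that every holomorphic
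map $g:\Delta\to D$ with $g(0)\in V_0$ satisfies $|g'(0)|\le C\delta(g(0))^\gamma$.
\end{lem}

\begin{proof}
Let $\rho$ be a real analytic defining function of $D$ near $a$. Choose a neighbourhood
$U_0\subset W$ of $a$ to which Lemma~\ref{l.disc} applies and such that $|\rho|\le Cd_D$ on
$D\cap U_0$. By (E1) and \eqref{e.phi}, $|\rho|\le C\delta^\eta\le-C\phi$ on $D\cap U_0$. Let
$V_0\Subset U_0$. Since $D$ is bounded, there is $r_1>0$, independent of $g$, such that
$\tilde g(\zeta)=g(r_1\zeta)$ maps $\Delta$ into $U_0$. The function $\phi\circ\tilde g$ is
subharmonic, so
$$
\int_\Delta|\rho\circ\tilde g|\,dA\le-C\int_\Delta\phi\circ\tilde g\,dA
\le-C\pi\,\phi(g(0))\le C\delta(g(0))^\eta .
$$
It remains to apply Lemma~\ref{l.disc} to $\tilde g$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.dist} in the general case]
We shall apply the maximum principle on the preimage of a disc in $D'$. Let $\ell$ be a linear
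form that separates the points of some fibre of $f$ consisting of $m$ distinct points, and put
$$
h(w)=\prod_{i\ne j}\big(\ell(z^i(w))-\ell(z^j(w))\big),
$$
with $h\equiv1$ if $m=1$. Then $h$ is bounded and holomorphic on $D'$, $h\not\equiv0$, and $f$
is an unbranched covering over $\{h\ne0\}$. Choose $V\ni a$ and $r_0>0$ such that
$\overline{B(z_0,r_0)}\subset V_0$ for all $z_0\in V$. Let $z_0\in D\cap V$, and suppose that
$w_0=f(z_0)$ lies in a small neighbourhood $V'$ of $a'$, to be specified in Step~1. By
continuity it suffices to prove \eqref{e.dist} at $z_0$ when $h(w_0)\ne0$. None of the
constants $c,C,c_1,C_1,C_2$ below depends on $z_0$.

\smallskip
{\it Step 1: a disc through $w_0$.}
There is $R>0$ such that, for $p\in\del D'$ near $a'$, the ball $B_p$ of radius $R$ tangent to
$\del D'$ at $p$ from the inside lies in $D'$. Fix a point $w^*$ with $h(w^*)\ne0$ within
$R/4$ of the centre of $B_{a'}$. Let $p\in\del D'$ be nearest to $w_0$. If $V'$ is small, then
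$w_0\in B_p$, $\dist(w_0,\del B_p)=d_{D'}(w_0)$, and $w^*$ is within $R/2$ of the centre of
$B_p$. Let $T$ be a biholomorphism of the unit ball onto $B_p$ with $T(0)=w^*$. It is
bi-Lipschitz, with constants independent of $p$. Restricting $T$ to a complex line through $0$
and $T^{-1}(w_0)$, we get a holomorphic map $\omega:\Delta\to D'$ and $\zeta_0\in\Delta$ with
\begin{equation}\label{e.omega}
\omega(0)=w^*,\quad \omega(\zeta_0)=w_0,\quad 1-|\zeta_0|\ge c\,d_{D'}(w_0),\quad
d_{D'}(\omega(\zeta))\ge c\,(1-|\zeta|).
\end{equation}
Put $s=(1-|\zeta_0|)/4$. Let $Z$ consist of the point $0$ and the zeros of $h\circ\omega$ in
$\{|\zeta|<1-s\}$. By Jensen's formula, the sum of $\log(1/|b|)$ over all zeros $b$ of
$h\circ\omega$ is at most $\log(\sup|h|/|h(w^*)|)$. Hence
\begin{equation}\label{e.count}
\#Z\le C/s .
\end{equation}

Set $\e=c_1s^{4/\gamma}$, where $c_1>0$ is a small constant, and
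$$
Y=\{(\zeta,z)\in\Delta\times D:\ f(z)=\omega(\zeta),\ \ |\zeta|\le1-2s,\ \
|z-z_0|\le r_0,\ \ \delta(z)\le\e\}.
$$
This set is compact because $f$ is proper. By \eqref{e.omega}, $\omega$ maps
$\{|\zeta|\le1/2\}$ into a fixed compact subset of $D'$, and $\delta$ is bounded below by a
positive constant on its preimage. So $|\zeta|>1/2$ on $Y$ if $c_1$ is small. We shall prove
that
\begin{equation}\label{e.goal}
\delta(z_0)\ge c\,s^{1/\eta}\e .
\end{equation}
Since $s\ge c\,d_{D'}(w_0)$, this gives \eqref{e.dist} with $1/\theta=1/\eta+4/\gamma$. If
$\delta(z_0)>\e$, then \eqref{e.goal} is clear. We therefore assume that $(\zeta_0,z_0)\in Y$.
Note that then $\zeta_0\notin Z$.

\smallskip
{\it Step 2: the branches of $f^{-1}\circ\omega$.}
Let $(\zeta,z)\in Y$ with $\zeta\notin Z$, and put $r=\min\{s,\dist(\zeta,Z)\}$ and $\mu=1/m$.
The function $h\circ\omega$ has no zeros in the disc $\Delta_1=\{\xi:|\xi-\zeta|<r\}$. So there
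is a holomorphic map $G:\Delta_1\to D$ with $f\circ G=\omega$ and $G(\zeta)=z$.
Lemma~\ref{l.kob} gives
\begin{equation}\label{e.G1}
|G'(\zeta)|\le C\e^\gamma/r .
\end{equation}
For a second bound, fix a coordinate $G_k$ of $G$ and consider
$Q(\xi,x)=\prod_{j=1}^m\big(x-z^j_k(\omega(\xi))\big)$. The coefficients of this polynomial in
$x$ are holomorphic and uniformly bounded for $\xi\in\Delta$, so they vary by at most $Cr/s$ on
$\Delta_1$. As $Q(\xi,G_k(\xi))=0$, we get $|Q(\zeta,G_k(\xi))|\le Cr/s$ for $\xi\in\Delta_1$.
The connected set $G_k(\Delta_1)$ thus lies in a union of $m$ discs of radius $(Cr/s)^\mu$, and
its diameter is at most $2m(Cr/s)^\mu$. By the Cauchy inequality,
\begin{equation}\label{e.G2}
|G'(\zeta)|\le C(r/s)^\mu/r .
\end{equation}
Multiplying \eqref{e.G1} and \eqref{e.G2} gives
$|G'(\zeta)|^2\le C\e^\gamma s^{-\mu}r^{\mu-2}$. Either $r=|\zeta-b|$ for some $b\in Z$, or
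$r=s$, in which case we use $0\in Z$ and $|\zeta|^{\mu-2}\ge1$. In both cases
\begin{equation}\label{e.G3}
|G'(\zeta)|^2\le C_1\e^\gamma s^{-2}\sum_{b\in Z}|\zeta-b|^{\mu-2}.
\end{equation}

Define
$$
\psi(\zeta)=\frac{8C_1}{\mu^2r_0^2}\,\e^\gamma s^{-2}\sum_{b\in Z}\big(|\zeta-b|^\mu-2\big),
\qquad\zeta\in\Delta .
$$
Since $\del_\zeta\del_{\bar\zeta}|\zeta-b|^\mu=\frac{\mu^2}{4}|\zeta-b|^{\mu-2}$, it follows
from \eqref{e.G3} that
\begin{equation}\label{e.lap}
\del_\zeta\del_{\bar\zeta}\psi(\zeta)>|G'(\zeta)|^2/r_0^2
\end{equation}
for all $\zeta$ and $G$ as above. By \eqref{e.count},
$0\ge\psi\ge-C_2\e^\gamma s^{-3}=-C_2c_1^\gamma s$. The constants $C_1$ and $C_2$ do not depend
on $c_1$, so we may fix $c_1$ so small that
\begin{equation}\label{e.psi}
-s\le\psi\le0 .
\end{equation}

\smallskip
{\it Step 3: the maximum principle.}
Consider on $Y$ the continuous function
$$
F(\zeta,z)=\phi(z)+c_0\e^\eta\Big[\log\frac{1-2s}{|\zeta|}-\frac{|z-z_0|^2}{r_0^2}
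+\psi(\zeta)\Big].
$$
The logarithm is less than $\log2<1$ on $Y$. If $|\zeta|=1-2s$ or $|z-z_0|=r_0$, the bracket is
nonpositive. If $\delta(z)=\e$, the bracket is less than $1$ and $\phi(z)\le-c_0\e^\eta$. Thus
$F\le0$ wherever one of the three inequalities defining $Y$ is an equality.

For $\tau>0$ let $F_\tau=F+\tau\sum_{b\in Z}\log(|\zeta-b|/2)$. This function is upper
semicontinuous, $F_\tau\le F$, and it attains its maximum on $Y$ at a point $(\zeta,z)$ with
$\zeta\notin Z$. Suppose that all three inequalities are strict at this point. Then
$(\xi,G(\xi))\in Y$ for $\xi$ near $\zeta$. By \eqref{e.lap}, near $\zeta$ the function
$F_\tau(\xi,G(\xi))$ is the sum of the subharmonic function $\phi\circ G$ and a smooth function
with positive Laplacian. It cannot have a local maximum at $\zeta$, a contradiction. Hence
$F_\tau\le0$ on $Y$, and letting $\tau\to0$ we obtain $F(\zeta_0,z_0)\le0$. By \eqref{e.phi}
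and \eqref{e.psi},
$$
C\delta(z_0)^\eta\ge-\phi(z_0)\ge c_0\e^\eta\Big(\log\frac{1-2s}{1-4s}-s\Big)
\ge c_0\e^\eta s .
$$
This is \eqref{e.goal}, and the proposition is proved.
\end{proof}

\section{Proof of Theorem~\ref{t.3}}\label{s.crit}

The proof of the next proposition is the tangent cone argument of \cite[Section~3]{PS},
arranged so that it uses only transversality and finiteness of the map.

\begin{propos}\label{p.crit}
Let $f:(\cx^n,0)\to(\cx^N,0)$, $n\ge2$, be a holomorphic germ with $f^{-1}(0)=\{0\}$. Let
$\rho'$ be a real $C^1$ function near $0\in\cx^N$ with $\rho'(0)=0$ and
$\nabla(\rho'\circ f)(0)\ne0$. If $E$ is an irreducible germ of dimension $n-1$ at $0$ on which
$\operatorname{rank}df<n$, then $\rho'\circ f$ takes both signs on every representative of $E$.
\end{propos}

\begin{proof}
Suppose not. Changing the sign of $\rho'$ if necessary, we have $\rho'\circ f\ge0$ on $E$.
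Choose linear coordinates in which $\rho'(w)=\re w_N+o(|w|)$. Then $df_N(0)\ne0$. Since $f$ is
finite, $E'=f(E)$ is an analytic germ of dimension $n-1$. Its tangent cone $\Gamma$ at $0$ is a
complex cone of dimension $n-1$ (see \cite{Ch}) contained in $\{\re w_N\ge0\}$, and hence in
$\{w_N=0\}$. Therefore $w_N=o(|w|)$ on $E'$.

Choose a linear map $P:\cx^N\to\cx^{n-1}$ with $\Gamma\cap\ker P=\{0\}$. Then $|w|\le C|Pw|$ on
$E'$ near $0$. So $g=P\circ f|_E$ is a finite map, and $f_N=o(|g|)$ on $E$. For suitable
representatives, $g$ is a branched covering of a neighbourhood of $0\in\cx^{n-1}$. There is a
holomorphic function $q\not\equiv0$ such that, over $\{q\ne0\}$, the set $E$ is smooth and $g$
is a locally biholomorphic covering. Let $e$ be a unit vector at which the lowest homogeneous
term of $q$ does not vanish. Then for some $c>0$ and all small $t>0$ the ball $B(te,ct)$ lies
in $\{q\ne0\}$, and so $g$ has a holomorphic section $\sigma_t:B(te,ct)\to E$.

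The function $H_t=f_N\circ\sigma_t$ satisfies $\sup|H_t|=o(t)$. By the Cauchy inequalities its
differential $\Lambda_t$ at $te$ tends to $0$ as $t\to0$. Put $p_t=\sigma_t(te)$, so that
$p_t\to0$. Since $f_N=H_t\circ P\circ f$ on $E$ near $p_t$, the linear form
$$
df_N(p_t)-\Lambda_t\circ P\circ df(p_t)
$$
vanishes on the hyperplane $T_{p_t}E$. It also vanishes on $\ker df(p_t)$. This kernel is
nonzero, and it is not contained in $T_{p_t}E$, where $P\circ df(p_t)$ is injective. Hence the
form is zero. Letting $t\to0$ we get $df_N(0)=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.3}]
Let $\rho'$ be a defining function of $D'$ near $f(a)$. Since $f$ is proper, near $a$ the
function $\rho'\circ f$ is negative on $D$ and zero on $\del D$. We claim that
$\nabla(\rho'\circ f)(a)\ne0$. For $N=n$ this is Theorem~\ref{t.es}. For $N>n$ we argue as in
\cite{PS}. By \cite{DF77} we may choose $\rho'$ of class $C^2$ so that $-(-\rho')^{3/4}$ is
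plurisubharmonic in $D'$ near $f(a)$. The Hopf lemma gives $|\rho'\circ f(a+tv)|^{3/4}\ge ct$
along the inner normal $v$ at $a$. If the gradient vanished, the left-hand side would be
$O(t^{3/2})$, which is impossible.

Thus $\rho'\circ f$ is a defining function of $D$ near $a$. In particular, the germ of
$f^{-1}(f(a))$ at $a$ lies in $\del D$. As $\del D$ is of finite type at $a$, this germ is the
point $a$. The theorem now follows from Proposition~\ref{p.crit}.
\end{proof}

We finish with the two examples announced in the introduction.

\begin{exa}
For $N>n$ the pseudoconvexity of $D'$ cannot be omitted, even if $D$ is strictly pseudoconvex
and $\del D'$ is real algebraic and of finite type at $f(a)$. Write $z_2=x+iy$, and let
$$
D=\{z\in\cx^2:\ x+|z_1|^2<0\},\qquad f(z)=(z_1,z_2^2,z_2^3,0).
$$
Let $D'=\{\rho'<0\}\subset\cx^4$, where
\begin{multline*}
\rho'=\re w_4+|w_1|^8-|w_1|^4\re w_2-\tfrac14(\im w_2)^2\\
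+|w_1w_2|^2+\re(w_3\bar w_2)+|w_3^2-w_2^3|^2 .
\end{multline*}
A direct computation gives
$$
\rho'\circ f=(x+|z_1|^2)\big[(|z_1|^2-x)(|z_1|^4+y^2)+|z_2|^4\big],
$$
and the bracket is positive on $D$. So $f:D\to D'$ is proper. Its critical set $\{z_2=0\}$
passes through $0\in\del D$ and does not meet $D$.

To see that $\del D'$ is of finite type at $0$, write $\rho'=\re(w_4+w_2^2/8)+H(X)$, where
\begin{gather*}
X=(w_1^4,\ w_1w_2,\ w_3^2-w_2^3,\ w_2,\ w_3-w_2/8,\ w_1^2w_2,\ w_1^2),\\
H(X)=|X_1|^2+|X_2|^2+|X_3|^2+\re(X_4\bar X_5)-\re(X_6\bar X_7).
\end{gather*}
Let $w(\zeta)$ be a holomorphic germ in $\del D'$ with $w(0)=0$. Separating pure and mixed
terms gives $w_4+w_2^2/8\equiv0$ and $H(X)\equiv0$. By polarization, the vectors $X(\zeta)$
span an isotropic subspace for $H$, which has signature $(5,2)$. So the functions $X_j(\zeta)$
span a space of dimension at most $2$.

Suppose that $w_1\not\equiv0$, and let $k$ be its order at $0$. Then this space is spanned by
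$w_1^2$ and $w_1^4$, and its nonzero elements have order $2k$ or $4k$. It contains both $w_2$
and $w_1w_2$, so $w_2\equiv0$. But then $H(X)=|w_1|^8+|w_3|^4\not\equiv0$. Hence $w_1\equiv0$.
Only $X_3,X_4,X_5$ remain, and the signature is now $(2,1)$. Therefore $w_2$, $w_3$ and
$w_3^2-w_2^3$ are constant multiples of one function. Comparing orders gives first
$w_3^2\equiv w_2^3$ and then $w_2\equiv w_3\equiv0$. Thus $w\equiv0$.
\end{exa}

\begin{exa}
Components of dimension $n-2$ need not enter $D$, even when both boundaries are pseudoconvex,
real analytic and of finite type. Take
$$
f(z)=(z_1,\dots,z_{n-2},\,z_{n-1}^2,\,z_{n-1}z_n,\,z_n),
$$
$D'=\{w\in\cx^{n+1}:\re w_{n+1}+|w_1|^2+\dots+|w_n|^2<0\}$ and $D=f^{-1}(D')$. The critical set
of $f$ is $\{z_{n-1}=z_n=0\}$. It contains $0\in\del D$ and is disjoint from $D$.
\end{exa}

\end{document}
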